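# Non-uniqueness in the Dirichlet problem for Trudinger's equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $p\ne2$ and $n\ge2$ we construct two different continuous weak solutions of Trudinger's equation with the same initial and boundary values. The data can be chosen nonnegative, or sign-changing and Hölder continuous. More generally, we determine all $(p,q)$ for which $\partial_t(|u|^{q-1}u)=\Delta_pu$ has uniqueness for continuous data, both with and without a sign condition. We also prove that, for $p>4/3$, nonnegative solutions of Trudinger's equation with finite energy are unique.

## 1. Introduction

Let $p>1$, $q>0$, $\beta(s)=|s|^{q-1}s$ and $A(\xi)=|\xi|^{p-2}\xi$. We consider
$$\partial_t\beta(u)=\Delta_pu:=\operatorname{div}A(\nabla u)\quad\text{in }\Omega_T=\Omega\times(0,T),\qquad\Omega\subset\mathbb R^n.\tag{1}$$
Trudinger's equation is the case $q=p-1$. A *solution with data $g$* is a distributional solution $u\in C(\overline{\Omega_T})$ with $\nabla u\in L^p_{\rm loc}(\Omega_T)$ and $u=g$ on the parabolic boundary $\partial_p\Omega_T$. It has *finite energy* if $\nabla u\in L^p(\Omega_T)$.

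Whether the data determine the solution is a long-standing question [LL, ALP, AP]. The best previous results that I know are the following.

* Otto [O] proved uniqueness of finite-energy solutions for time-independent lateral data.
* Lindgren and Lindqvist [LL] proved comparison for nonnegative local weak solutions of Trudinger's equation when one of them is bounded away from zero. Bögelein and Strunk [BS] also assume strict positivity.
* For Trudinger's equation with $p\ge2$ and $C^2$ data, finite-energy solutions are unique. This is due to Lindqvist, Parviainen and Sarsa in the nonnegative case (see [AP, §1]), and to Anttila, Lindqvist and Parviainen [ALP] in general.
* Anttila and Parviainen [AP] extended this to all $p>1$ and to data that are $\alpha$-Hölder in time, where $\alpha>1/p$ if $p<2$ and $\alpha>(2p-2)/(3p-2)$ if $p\ge2$.

We show that the answer in general is negative. For $p\ne2$ put
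$$\mu=\frac{q-1}{p-2}.$$
Trudinger's equation has $\mu=1$. The condition $0<\mu<1$ means that $q$ lies strictly between $1$ and $p-1$.

**Theorem A.** Let $n\ge2$, $p\ne2$ and $T>0$. Let $\Omega$ be a bounded convex domain whose boundary contains a flat piece, for instance a cube.

(a) If $\mu<0$ or $\mu\ge1$, there are continuous data $g\ge0$ with two different solutions, both positive in $\Omega_T$.

(b) If $0<\mu\le1$, there are Hölder continuous data with two different solutions.

**Theorem B.** Let $\Omega$ be any bounded open set.

(a) If $p=2$ or $q=1$, solutions are unique.

(b) If $0<\mu<1$ and $u,v$ are solutions with $v\ge0$ and $u\le v$ on $\partial_p\Omega_T$, then $u\le v$.

Theorem B(a) is classical. Together, the two theorems give a complete classification in the domains of Theorem A:

* Uniqueness holds for all continuous data **if and only if** $p=2$ or $q=1$.
* Uniqueness holds for all nonnegative continuous data **if and only if** $p=2$ or $0\le\mu<1$.

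In particular, the positivity hypothesis of [LL] cannot simply be dropped. It can be replaced by finite energy.

**Theorem C.** Let $q=p-1$ and $p>4/3$, and let $\Omega$ be a bounded domain. If $u,v\ge0$ are solutions, $u\le v$ on $\partial_p\Omega_T$, and $u$ has finite energy, then $u\le v$.

Some cases are not settled here: Theorem A for $n=1$, Theorem C for $p\le4/3$, and uniqueness of sign-changing solutions with rough data within the finite-energy class. I do not claim that the solutions in Theorem A have finite energy.

**Method.** Uchida [U] treats $\beta$ as arbitrary, and solves (1) for every $p>1$ by implicit time steps whose bounds come from monotonicity alone. Lemma 3 follows this scheme to obtain solutions for all the exponents we need.

The new step exploits the fact that solutions near different levels see different nonlinearities. Near a level $a\neq0$, equation (1) is approximately the $p$-parabolic equation, with a clock set by $\beta'(a)$. A lemma of Wolff [W] implies that the effective value of oscillating boundary data depends on their frequency. One boundary oscillation can therefore push two solutions apart. Repeating this on infinitely many scales, in the spirit of Wolff's gap series, gives Theorem A.

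## 2. Tools

Equation (1) is invariant under translations in $(x,t)$, under $u\mapsto-u$, and under the parabolic dilations $(x,t)\mapsto(sx,s^pt)$. We state lower bounds and use their mirror images without comment. All constants may depend on $n,p,q$.

### 2.1. Strict comparison

In this subsection $\beta$ may be any continuous nondecreasing function. We recall the chain rule of [AL, O].

Let $u\in L^p(t_1,t_2;W^{1,p}(D))$ be bounded, with $\partial_t\beta(u)\le\operatorname{div}X$ and $X\in L^{p'}$. Let $k\in W^{1,p}(D)$ be bounded, and let $H\ge0$ be Lipschitz and nondecreasing. Let $\zeta\ge0$ be smooth, vanish near $t_1$ and $t_2$, and satisfy $\zeta H(u-k)\in L^p(W_0^{1,p})$. Then
$$\iint X\cdot\nabla\big(\zeta H(u-k)\big)\le\iint\zeta_t\,j(u),\qquad j(u)=\int_k^uH(s-k)\,d\beta(s).\tag{2}$$
This follows by Steklov averaging from
$$H(u(t)-k)\,[\beta(u(t))-\beta(u(t-\tau))]\ge j(u(t))-j(u(t-\tau)).$$
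If $\partial_t\beta(u)=\operatorname{div}X$, forward differences give equality in (2), and the sign of $H$ is irrelevant.

**Lemma 1** (cf. [O, ALP]). Let $u$ be a bounded subsolution and $v$ a bounded supersolution, both in $L^p(t_1,t_2;W^{1,p}(D))$. Suppose that $(u(t)-v(s))_+\in W^{1,p}_0(D)$ for a.e. $t,s$ with $|t-s|$ small. Then $\int_D(\beta(u)-\beta(v))_+\,dx$ is essentially nonincreasing in time.

*Proof.* Apply (2) to $u(t)$ with $k=v(s)$, and to $-v(s)$ with $k=-u(t)$. Take $H(r)=\min(1,r_+/\varepsilon)$ and $\zeta=\zeta_0(\frac{t+s}2)\varrho(t-s)$, where $\varrho$ is a narrow mollifier. Integrate in the other time variable and add. The flux terms have a nonnegative sum because $A$ is monotone. Letting $\varepsilon\to0$ gives
$$\iiint\big(\beta(u(t))-\beta(v(s))\big)_+\,\zeta_0'\big(\tfrac{t+s}2\big)\varrho(t-s)\ge0.$$
Now let $\varrho$ tend to the Dirac mass. ∎

Shrinking the cylinder gives *strict comparison* for (1): if a continuous subsolution $u$ and supersolution $v$ satisfy $u<v$ on the parabolic boundary, then $u\le v$ inside. In particular, nonnegative data give nonnegative solutions.

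### 2.2. Barriers

Fix a bound $M$ for $|u|$. Let $\beta_M$ equal $\beta+\beta(M+1)+1$ on $[-M-1,M+1]$, extended continuously by constants. Then
$$\Psi(s)=\int_0^s\beta_M(r)^{-1/(p-1)}\,dr$$
is increasing and bi-Lipschitz. Call a smooth function $W$ a *barrier* if
$$\nabla W\ne0,\qquad\Delta_pW\ge0,\qquad W_t\le|\nabla W|^p.$$
These conditions do not involve $\beta$. They are preserved by parabolic dilations and by adding constants.

The function $w=\Psi^{-1}(W)$ satisfies $A(\nabla w)=\beta_M(w)A(\nabla W)$. Hence
$$\partial_t\beta_M(w)-\Delta_pw=(\beta_M\circ\Psi^{-1})'(W)\,(W_t-|\nabla W|^p)-\beta_M(w)\Delta_pW\le0.$$
Lemma 1, applied with $\beta_M$, shows that for every continuous solution with $|u|\le M$,
$$W\le\Psi(u)\text{ on the parabolic boundary of a cylinder}\ \Longrightarrow\ W\le\Psi(u)\text{ inside}.\tag{3}$$

If $\rho$ is smooth and $\nabla\rho\ne0$ on a compact set, then for large $N$ we have on that set
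$$\Delta_pe^{N\rho}=(Ne^{N\rho})^{p-1}\big(\Delta_p\rho+(p-1)N|\nabla\rho|^p\big)\ge0.\tag{4}$$

**Lemma 2.** Let $D$ be convex and $x_0\in\partial D$. Let $u$ solve (1) in $\{x\in D,\ |x-x_0|<r,\ |t-t_0|<r\}$, with $|u|\le M$. Suppose that $u\ge a$ on $\partial D$, either continuously or, if $u$ has finite energy, in the sense of traces. Then
$$u(x,t)\ge a-C(r,M)\,(|x-x_0|+|t-t_0|).$$

*Proof.* We may assume $|a|\le M$. Take a unit vector $\nu$ with $\nu\cdot(x-x_0)\ge0$ on $D$, and put
$$\rho=-\nu\cdot(x-x_0)-|x-x_0|^2-(t-t_0)^2.$$
Then $\rho\le0$ and $|\nabla\rho|\ge1$. Fix $N$ as in (4). Since $p>1$, the function $W=\Psi(a)+L(e^{N\rho}-1)$ is a barrier for large $L$. For large $L$ it also lies below $\Psi(-M)$ where $|x-x_0|=r$ or $t=t_0-r$. Thus $W\le\Psi(u)$, by (3) or directly by Lemma 1. ∎

### 2.3. Existence

We use known interior estimates. Bounded weak solutions of (1) are locally Hölder continuous, uniformly in terms of the bounds, in each of these cases:

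* $\mu\le1$, that is, $q=p-1$ [BDL], or $p>2$ and $q<p-1$ [BDLS], or $p<2$ and $q>p-1$ [LS].
* $u$ lies between two positive constants. Then $\beta(u)$ solves an equation of $p$-parabolic type, and [D, Chapters III–IV] applies.

These references assume continuity in time with values in $L^{q+1}_{\rm loc}$, which is a standard consequence of (2).

**Lemma 3.** Let $D$ be a bounded convex domain. Let $g$ be Lipschitz on $\overline D\times[t_0,\infty)$, with $|g|\le M$, and equal to a fixed affine function of $x$ for $t$ near $t_0$. Assume either that $\mu\le1$, or that $g\ge l$ for an affine function $l(x)$ positive in $D$.

Then there is a solution with data $g$ and with finite energy on bounded time intervals. It satisfies $|u|\le M$, and $u\ge l$ in the second case. For fixed $D,M,l$, equicontinuous data give equicontinuous solutions. Locally uniform limits of solutions are solutions.

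*Proof.* We follow [U, §4]. With $u^0=g(\cdot,t_0)$ and $g^k=g(\cdot,t_0+k\tau)$, solve
$$\beta_M(u^k)-\tau\Delta_pu^k=\beta_M(u^{k-1}),\qquad u^k-g^k\in W_0^{1,p}(D),$$
by convex minimization. Testing with $(\pm u^k-M)_+$ gives $|u^k|\le M$ by induction, so $\beta_M$ may be replaced by $\beta$. In the second case, testing with $(l-u^k)_+$ gives $u^k\ge l$. Also $u^k=u^0$ as long as the data have not moved.

Let $u_\tau$ be the piecewise constant interpolant, and work on bounded time intervals. Testing with $u^k-g^k$ and summing by parts bounds $u_\tau$ in $L^p(W^{1,p})$. The equation then bounds the difference quotients of $\beta(u_\tau)$ in $L^{p'}(W^{-1,p'})$. Along a subsequence, $u_\tau\rightharpoonup u$, $A(\nabla u_\tau)\rightharpoonup X$, and $\beta(u_\tau)$ converges strongly in $L^{p'}(W^{-1,p'})$. Therefore
$$\iint(\beta(u_\tau)-\beta(u))(u_\tau-u)\to0.$$
So $u_\tau\to u$ in measure and $\partial_t\beta(u)=\operatorname{div}X$.

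Now test with $\zeta u^k$, where $0\le\zeta\in C_c^\infty$. With $j(s)=\int_0^sr\,d\beta(r)$ we get
$$\limsup\iint\zeta|\nabla u_\tau|^p\le\iint\big(j(u)\zeta_t-uX\cdot\nabla\zeta\big)=\iint\zeta X\cdot\nabla u,$$
where the equality is (2). Minty's argument gives $X=A(\nabla u)$. The same argument, with the Caccioppoli estimate from (2), treats locally uniform limits of solutions.

Finally, extend $u$ as a stationary function to $t<t_0$. Lemma 2 and the interior estimates give the modulus of continuity. ∎

### 2.4. Thin boundary sets are invisible

From now through Section 5, $n\ge2$ and $p\ne2$. Write $x=(x',y)$ and $z=(x',t)\in\Gamma:=\mathbb R^n$, and regard functions as $u(z,y)$. For a bounded open set $O\subset\Gamma$, let $\mathcal S(O)$ be the set of continuous functions $u:O\times[0,1)\to[-2,2]$ that solve (1) for $y>0$.

**Lemma 4.** Let $\Sigma\subset\Gamma$ be a locally finite union of hyperplanes, none of the form $\{t=\text{const}\}$. Let $Z\subset O$ be compact, $a\in\mathbb R$ and $\eta>0$. For every sufficiently small $\delta>0$ there is a compact set $F\subset O\setminus\Sigma$ such that, for $u\in\mathcal S(O)$ and $0\le\delta'\le\delta/2$,
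$$u(\cdot,\delta')\ge a\text{ on }F\quad\Longrightarrow\quad u(\cdot,\delta)\ge a-\eta\text{ on }Z.$$

*Proof.* We may assume $|a|\le2$. Exhaust $O\setminus\Sigma$ by compact sets $F_k\subset\operatorname{int}F_{k+1}$. For $0<y<1/2$, let $U_k(z,y)$ be the infimum of $\Psi(u(z,\delta'+y))$ over all $u\in\mathcal S(O)$ and $\delta'\le1/2$ with $u(\cdot,\delta')\ge a$ on $F_k$. The $U_k$ increase with $k$. Form the Barles–Perthame relaxed limit
$$U(X)=\sup_k\ \inf_{|X'-X|<1/k}U_k(X').$$

A continuous function that lies strictly below $U$ on a compact set lies below $U_k$ there for large $k$. Hence (3) holds with $U$ in place of $\Psi(u)$, on compact cylinders in $\{y>0\}$. By Lemma 2, $U\ge\Psi(a)-Cy$ locally over $O\setminus\Sigma$.

It suffices to prove that for each $z_0\in O$,
$$m:=\liminf_{z\to z_0,\ y\downarrow0}U(z,y)\ge\Psi(a).\tag{5}$$
Indeed, (5) gives $U>\Psi(a-\eta)$ on $Z\times[\delta/2,\delta]$ for small $\delta$, and we then take $F=F_k$ with $k$ large.

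Suppose that $m<\Psi(a)$. Let $J$ be the number of hyperplanes through $z_0$. Each has the form $e\cdot x'+ct=d$ with $|e|=1$. Choose $\xi\in\mathbb R^{n-1}$ with $|e\cdot\xi|\ge6$ for all of them. For $i=0,\dots,J$ put
$$\rho_i=2-y-|x'-i(1-y)\xi|^2-(t/\tau)^2$$
on the cylinder
$$Q=\{|x'|\le2+J|\xi|,\ 0\le y\le2,\ |t|\le2\tau\}.$$
The spatial gradient of $\rho_i$ does not vanish. On the parabolic boundary of $Q$ we have $\rho_i\le0$, except on the part of the bottom where $|x'-i\xi|<\sqrt2$.

Choose $N$ as in (4); it does not depend on $\tau$. Next choose $\kappa>0$ with $\kappa e^{2N}<\Psi(a)-m$. Then choose $\tau$ so large that the functions
$$W_i=m-\varepsilon+\kappa(e^{N\rho_i}-1),\qquad\varepsilon=\tfrac12\kappa(e^N-1),$$
are barriers.

Let $(z_1,y_1)$ be close to $(z_0,0)$, with $z_1=(x_1',t_1)$. Dilate $Q$ and the $W_i$ parabolically by the factor $y_1$, and center them at $z_1$. Then $U>m-\varepsilon$ on this cylinder.

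The time-$t_1$ slice of each hyperplane is closer than $3y_1$ to at most one of the points $x_1'+iy_1\xi$. So one of these points is at distance at least $3y_1$ from all the slices. During the lifetime of the cylinder the slices move by $O(y_1^p)=o(y_1)$. For this $i$, the image of the bottom patch $\{|x'-i\xi|\le2\}$ therefore misses $\Sigma$, and $U>W_i$ just above it.

Apply (3) after raising the bottom slightly. This gives
$$U(z_1,y_1)\ge m-\varepsilon+\kappa(e^N-1)=m+\varepsilon,$$
which contradicts the definition of $m$. ∎

## 3. Effective boundary values depend on frequency

This section concerns the $p$-parabolic equation
$$w_t=\Delta_pw.\tag{6}$$
Constants can be added to its solutions, so strict comparison gives the usual comparison principle.

A *pattern* is a Lipschitz function $h(x_1,t)$ on $\Gamma$, periodic in each variable. Given $m\le\min h$, let $W_R$ solve (6) in $Q_R=(-R,R)^n\times(0,R)$ with data
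$$\min\{h(z),\ m+(R-1-|(z,y)|_\infty)_+\}.$$
On the bottom $\{y=0\}$ we have $W_R\le h$. On the rest of the parabolic boundary, $W_R=m$. Comparison with time translates gives $\partial_tW_R\in L^\infty$.

The next lemma constructs the boundary-layer tail familiar from homogenization, as in [BM].

**Lemma 5.**

(i) Two bounded solutions of (6) on $\Gamma\times[0,\infty)$ that are periodic in $z$ with the same periods, and ordered on $\{y=0\}$, are ordered everywhere.

(ii) As $R\to\infty$, $W_R$ converges locally uniformly to the unique such solution $w_h$ with trace $h$.

(iii) If uniformly bounded patterns $h_j$ converge locally uniformly to a pattern $h$, then $w_{h_j}\to w_h$ locally uniformly.

(iv) There is a number $\mathcal H(h)$ with $|w_h(\cdot,y)-\mathcal H(h)|\le Cy^{-\alpha}$ for $y\ge1$. Here $C,\alpha>0$ depend only on bounds for $|h|$ and for the periods.

*Proof.* (i) Over one period, the Caccioppoli estimate gives $\iint_{R<y<2R}|\nabla w_i|^p\le CR^{1-p}$. Test the difference of the equations with $(w_1-w_2-\varepsilon)_+\zeta(y/R)$, where $\zeta$ cuts off between $1$ and $2$. The time term vanishes by periodicity, and the cutoff error is $O(R^{1-p})$. By strict monotonicity of $A$, we get $\nabla(w_1-w_2-\varepsilon)_+=0$. Thus $w_1\le w_2+\varepsilon$.

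(ii) By comparison, $W_R$ increases with $R$. Also $W_R\le W_{R'}(\cdot+\pi)$ for every translation $\pi$ that preserves $h$ and all large $R'$. Lemma 2 and the interior estimates give local equicontinuity. So the limit is a bounded solution with trace $h$, invariant under all such $\pi$. Uniqueness follows from (i).

(iii) Take for $m$ a common lower bound. For fixed $R$, comparison gives $w_{h_j}\ge W_R-o(1)$ in $Q_R$. Apply the same argument to $-h_j$, and use (ii).

(iv) By (i), the ranges of $w_h(\cdot,y)$ decrease with $y$. After a parabolic dilation that takes height $y$ to height $1$, a period cell has diameter $O(1/y)$. The interior Hölder estimate bounds the oscillation over it by $Cy^{-\alpha}$. ∎

The functional $\mathcal H$ is monotone and odd, and it commutes with adding constants. It is invariant under translations and parabolic dilations. If $f=f(x_1)$, then $w_f$ is stationary and $p$-harmonic, so $\mathcal H(\lambda f)=\lambda\mathcal H(f)$.

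We need the following result of Wolff [W, Lemma 1] for $p>2$ and Lewis [Le] for $1<p<2$; see also [ALV, §1].

> For $p\ne2$ there is a bounded Lipschitz function on the closed upper half-plane which is $p$-harmonic inside, is $1$-periodic in $x_1$, tends to $0$ as $y\to\infty$, and has nonzero mean on $\{y=0\}$.

It follows that $\mathcal H$ is not additive on $1$-periodic functions of $x_1$. Otherwise, averaging translates would give $\mathcal H(f)=\int_0^1f$ for every such $f$.

Write $h^\omega(x_1,t)=h(x_1,\omega t)$.

**Lemma 6.** For every positive $\rho\ne1$ there is a pattern $h$ with $\mathcal H(h^\rho)>\mathcal H(h)$.

*Proof.* By non-additivity, after subtracting constants, there are $1$-periodic patterns $f(x_1)$ and $k(x_1)$ with
$$\mathcal H(f+k)=\mathcal H(f-k)=0,\qquad\mathcal H(f)\ne0.$$
Let $\sigma(t)$ be a trapezoidal wave between $-1$ and $1$, with $\sigma(t+1)=-\sigma(t)$ and with linear transitions of length $\varepsilon$. Put
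$$h=f+\sigma k,\qquad e(s)=\mathcal H(f+sk),\qquad\phi(t)=e(\sigma(t)).$$
The function $e$ is Lipschitz, so $\phi$ is a pattern.

*High frequency.* Let $\omega\to\infty$, and dilate parabolically by $\omega^{1/p}$ about points with $x_1\to x^*$. The data $h^\omega$ then converge locally uniformly to $f(x^*)+\sigma(t)k(x^*)$. By oddness and $\sigma(t+1)=-\sigma(t)$, this pattern has effective value $f(x^*)$. So Lemma 5(iii) and (iv) give, for fixed $Y$ and uniformly in $z$,
$$|w_{h^\omega}(z,Y\omega^{-1/p})-f(x_1)|\le CY^{-\alpha}+o(1).$$
Compare with $w_f$ above this height, using Lemma 5(i), and then let $Y\to\infty$. We obtain $\mathcal H(h^\omega)\to\mathcal H(f)$.

*Low frequency.* Let $\omega\to0$. Near times $t$ with $\omega t\to t^*$ modulo $2$, the data converge to the stationary pattern $f+\sigma(t^*)k$. Hence, uniformly in $z$,
$$|w_{h^\omega}(z,Y)-\phi(\omega t)|\le CY^{-\alpha}+o(1).$$
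Dilation invariance gives $\mathcal H(\phi^\omega)=\mathcal H(\phi)$. So the same comparison yields $\mathcal H(h^\omega)\to\mathcal H(\phi)$.

*The two limits differ for small $\varepsilon$.* The size of $\phi$ and its variation per period are bounded independently of $\varepsilon$. It vanishes outside a set of measure $2\varepsilon$ per period. Put $\Theta=\phi(t)(1-y/r)_+$ with $r=\varepsilon^{1/p}$. For $\eta>0$, test the equation for $w_\phi(t,y)$ with $V=(w_\phi-\Theta-\eta)_+$, cutting off at infinity as in Lemma 5(i). Over one period,
$$\iint A(V_y+\Theta_y)V_y=-\iint\Theta_tV\le Cr.$$
Therefore
$$\iint|V_y|^p\le C(r+\varepsilon r^{1-p})\le C\varepsilon^{1/p}.$$
Since $V=0$ on $\{y=0\}$ and $\eta$ is arbitrary, $(w_\phi(\cdot,Y))_+\to0$ in $L^p$ for each fixed $Y$. Lemma 5(iv) and the mirror argument give $\mathcal H(\phi)\to0$ as $\varepsilon\to0$.

Fix $\varepsilon$ with $\mathcal H(\phi)\ne\mathcal H(f)$. The sequence $\mathcal H(h^{\rho^j})$, $j\in\mathbb Z$, is then not constant. So one of the patterns $\pm h^{\rho^j}$ has the required property. ∎

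## 4. An amplifier

Fix $0<L\le1$, an interval $I=[0,L]$ or $I=[-L,L]$, and an *input* $(a_0,b_0)$ with $a_0>0\ge b_0$.

A *design* in $O$ consists of disjoint compact sets $E,P\subset O$, a locally constant function $G:E\to I$, and a number $r\in(0,1)$. Let $u\in\mathcal S(O)$ satisfy $u(\cdot,0)=G$ on $E$. We call $u$

* *high* if $u(\cdot,y)\ge a_0-r$ on $P$ for some $y\in[0,r]$;
* *low* if $u(\cdot,y)\le b_0+r$ on $P$ for some $y\in[0,r]$.

Thus high and low solutions have the same data on $E$, and the input is fed in on $P$.

A pair $(f_+,f_-)$ of continuous functions on $\Gamma$ is *attainable* if the following holds. For every bounded open $O$, every compact $Z\subset O$, every $\eta>0$ and every sufficiently small $\delta>0$, there is a design in $O$ such that on $Z$,
$$u(\cdot,\delta)\ge f_+-\eta\ \text{ for all high }u,\qquad u(\cdot,\delta)\le f_-+\eta\ \text{ for all low }u.$$

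Let $K\subset\mathbb R^2$ be the set of attainable constant pairs $(a,b)$. It is closed, and it is stable under decreasing $a$ or increasing $b$.

By Lemma 2, $K$ contains $(c,c)$ for every $c\in I$: take for $E$ a compact neighborhood of $Z$, with $G=c$ and $P=\emptyset$. It also contains $(a_0,b_0)$: take for $P$ such a neighborhood, with $E=\emptyset$ and $r=\min(\delta,\eta/2)$.

We tile $\Gamma$ by lattice translates of
$$B_0=\{|x_1+t|<1,\ |x_1-t|<1,\ |x_i|<1\text{ for }2\le i\le n-1\}.$$
The faces of this tiling, and of its dilates, form a set $\Sigma$ as in Lemma 4. For a tile $B$, let $B^*$ be the concentric copy three times as large.

**Lemma 7.** A continuous pair $(f_+,f_-)$ with values in $K$ is attainable.

*Proof.* Given $O,Z,\eta$, take a fine dilate of the tiling. For each tile $B$ whose closure meets $Z$, we may assume that $B^*\subset O$ and that $f_\pm$ oscillate by less than $\eta$ on $B^*$.

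Apply Lemma 4 to $\overline B\subset B^*$ with $a=\inf_{B^*}f_+-\eta$, and its mirror image with $\sup_{B^*}f_-+\eta$. For small $\delta$, let $F$ be the union of the resulting compact sets.

For each tile $B'$ meeting $F$, the value of $(f_+,f_-)$ at its center lies in $K$. Choose a design in $B'$ that attains this value on $F\cap B'$ with error $\eta$. Use one height $\delta'\le\delta/2$ for all these finitely many tiles. The union of the designs, with the smallest $r$, attains $(f_+,f_-)$ on $Z$ at height $\delta$ with error $3\eta$. ∎

Let $h$ be continuous and periodic on $\Gamma$, and let $Y\ge2$. Write $h\succeq_Ya$ if there are $R>Y$ and $\sigma>0$ with the following property. For every $z_0\in\Gamma$ and every continuous solution $u$ of (1) on the closure of $(z_0,0)+Q_R$,
$$u\ge\min h-\sigma\ \text{ and }\ u(\cdot,0)\ge h-\sigma\quad\Longrightarrow\quad u(z_0,y)\ge a\ \text{ for }Y-1\le y\le Y.$$
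Write $h\preceq_Yb$ if $-h\succeq_Y-b$.

**Lemma 8.** If $(h_+,h_-)$ takes values in $K$, $h_+\succeq_Ya$ and $h_-\preceq_Yb$, then $(a,b)\in K$.

*Proof.* Take $R,\sigma$ that work for both relations. Let $Z'\subset O$ be a compact neighborhood of $Z$. Given a small $\delta$, put $s=\delta/Y$ and $f_\pm(z)=h_\pm(x'/s,t/s^p)$. By Lemma 7, some design attains $(f_+,f_-)$ on $Z'$ with error $\sigma/2$, at a height $\delta'<s$.

Let $u$ be high. On a fixed neighborhood of $Z$, Lemma 2 gives
$$u(z,\delta'+y)\ge\min h_+-\sigma/2-Cy,$$
with $C$ independent of $\delta$. For small $\delta$, the solution $u(sx',s^pt,\delta'+sy)$ therefore satisfies both hypotheses in the definition of $h_+\succeq_Ya$, about each rescaled point of $Z$. Since $(\delta-\delta')/s\in[Y-1,Y]$, we get $u(\cdot,\delta)\ge a$ on $Z$. Low solutions are treated in the same way. ∎

**Lemma 9.** Let $h$ be a pattern and $\eta>0$. The following hold for all large $Y$.

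(i) Suppose that $h=h(x_1)$, and that $\mu\le1$ or $\min h>0$. Then $h\succeq_Y\mathcal H(h)-3\eta$ and $h\preceq_Y\mathcal H(h)+3\eta$.

(ii) Let $a>0$, let $\varepsilon>0$ be sufficiently small, and put $c=\varepsilon^{p-2}/\beta'(a)$. Every continuous periodic $\tilde h$ with $|\tilde h-a-\varepsilon h^c|\le\varepsilon\eta$ satisfies
$$\tilde h\succeq_Ya+\varepsilon(\mathcal H(h)-5\eta),\qquad\tilde h\preceq_Ya+\varepsilon(\mathcal H(h)+5\eta).$$

*Proof.* We prove the lower bounds; the upper bounds use the mirror constructions. Let $m=\min h$, and let $\Pi$ be a period cell. For large $Y$, Lemma 5 gives $R$ such that $W=W_R$ satisfies
$$W\ge\mathcal H(h)-\eta\quad\text{on }\Pi\times[Y-1,Y].$$

(i) If $m>0$, we may assume $\eta<m$. Put
$$D=(-R,R)^{n-1}\times(0,R),\qquad f=\min\{h,\ m+(R-1-|x|_\infty)_+\}.$$
Let $k$ be $p$-harmonic in $D$ with boundary values $f-\eta$. Comparison for (6) gives $k\ge W-\eta$.

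By Lemma 3 there is a solution $w$ of (1) in $D\times(0,\infty)$ with data $\min\{f,m+(t-1)_+\}-\eta$. For large times its lateral values are those of $k$. So (2), with $H(s)=s$, gives
$$\int^\infty\!\!\int_D\big(A(\nabla w)-A(\nabla k)\big)\cdot\nabla(w-k)\,dx\,dt<\infty.$$
Hence $w(\cdot,t_j)\to k$ in $W^{1,p}(D)$ along some sequence $t_j\to\infty$. By equicontinuity the convergence is uniform. Fix a time $t_*$ with $w(\cdot,t_*)\ge k-\eta$.

Take $\sigma=\eta/2$. Given $z_0$, translate $w$ by a spatial period and in time, so that $z_0$ lies over the spatial cell at time $t_*$. Strict comparison of $u$ with this translate proves (i), with a larger box in the definition of $\succeq_Y$.

(ii) On the box $Q_R$ rescaled in time, put
$$w(x,t)=a+\varepsilon\Big[W(x,ct)-3\eta-\frac{\eta(ct+R)}{2R}\Big].$$
Then
$$\partial_t\beta(w)-\Delta_pw=\varepsilon^{p-1}\Big[\frac{\beta'(w)}{\beta'(a)}\Big(W_t-\frac\eta{2R}\Big)-W_t\Big].$$
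This is nonpositive for small $\varepsilon$, because $W_t$ is bounded. Take $\sigma=\varepsilon\eta$. The hypotheses on $u$ then give $u>w$ on the parabolic boundary, and the same holds for translates of $w$ by periods of $h^c$. Strict comparison gives the claim, again with a larger box. ∎

The next proposition says that an arbitrarily small input can be amplified to a fixed size.

**Proposition 10.**

(a) If $\mu<0$ or $\mu\ge1$, and $I=[0,L]$, then $(L,0)\in K$.

(b) If $0<\mu\le1$, $I=[-1,1]$ and $b_0=-a_0$, then $(\frac12,-\frac12)\in K$.

*Proof.* For $b\in I$ put
$$\psi(b)=\max\{a\le L:(a,b)\in K\}.$$
This function is nondecreasing and upper semicontinuous. It satisfies $\psi(b)\ge b$, $\psi(L)=L$ and $\psi(0)>0$. Let $J=(0,L]$ in case (a) and $J=I$ in case (b).

*Step 1: $\psi$ is concave on $J$.* Let $b_1<b_2$ lie in $J$, and put $a_i=\psi(b_i)$. Choose $1$-periodic patterns $0\le f_0\le\dots\le f_N\le1$, depending only on $x_1$, with $f_{j+1}=1$ on $\operatorname{supp}f_j$. Let all of them equal $1$ for $|x_1|\le\frac18$ and $0$ for $\frac14\le|x_1|\le\frac12$.

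By the strong maximum principle for $p$-harmonic functions, the numbers $\mathcal H(f_j)$ lie in a compact subset of $(0,1)$ independent of $N$. For some $j$ we have $\mathcal H(f_{j+1})-\mathcal H(f_j)\le1/N$. Put
$$h_+=a_1+(a_2-a_1)f_j,\qquad h_-=b_1+(b_2-b_1)f_{j+1}.$$
At each point either $f_j=0$ or $f_{j+1}=1$, so $(h_+,h_-)$ takes values in $K$. Lemmas 8 and 9(i) give $(\mathcal H(h_+),\mathcal H(h_-))\in K$.

Letting $N\to\infty$, we find $\theta\in(0,1)$ with
$$\psi((1-\theta)b_1+\theta b_2)\ge(1-\theta)\psi(b_1)+\theta\psi(b_2).$$
This implies concavity. Indeed, the set where $\psi$ lies strictly below a given chord is open. Applying the inequality to the endpoints of a component shows that this set is empty.

*Step 2: a differential equation for $\psi$.* Suppose that $\psi$ is differentiable at $b\in(0,L)$ and that $a=\psi(b)<L$. By concavity,
$$\lambda:=\psi'(b)\ge\frac{L-a}{L-b}>0.\tag{7}$$
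For small $\varepsilon>0$ put
$$c_+=\frac{(\lambda\varepsilon)^{p-2}}{\beta'(a)},\qquad c_-=\frac{\varepsilon^{p-2}}{\beta'(b)},\qquad\rho=\frac{c_-}{c_+}=\lambda^{2-p}\Big(\frac ab\Big)^{q-1}.$$
For any pattern $h$, the functions
$$h_-=b+\varepsilon h^{c_-},\qquad h_+=\psi(h_-)=a+\lambda\varepsilon\,(h^\rho)^{c_+}+o(\varepsilon)$$
form a pair $(h_+,h_-)$ with values in $K$. For each $\eta>0$ and all small $\varepsilon$, Lemmas 8 and 9(ii) give
$$a+\lambda\varepsilon(\mathcal H(h^\rho)-5\eta)\le\psi\big(b+\varepsilon(\mathcal H(h)+5\eta)\big).$$
Let $\varepsilon\to0$ and then $\eta\to0$. We get $\mathcal H(h^\rho)\le\mathcal H(h)$ for every pattern $h$. Lemma 6 forces $\rho=1$, that is,
$$\psi'(b)=\Big(\frac{\psi(b)}b\Big)^{\mu}.\tag{8}$$

*Step 3: $\psi(0)=L$.* Suppose not. Since $\psi$ is right-continuous, (7) and (8) hold for a.e. small $b>0$, while $\psi(b)\to\psi(0)\in(0,L)$ as $b\downarrow0$.

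* If $\mu\ge1$, then (8) makes $\psi'$ non-integrable at $0$, which is impossible.
* If $\mu<0$, then (8) gives $\psi'(b)\to0$, contrary to (7).
* In case (b), (8) gives $\psi'(b)\to\infty$, contrary to concavity on $[-1,1]$.

So $(L,0)\in K$, which proves (a).

In case (b), the symmetry $u\mapsto-u$ also gives $(0,-1)\in K$. Thus $\psi(-1)\ge0$ and $\psi(0)=1$. Concavity yields $\psi(-\frac12)\ge\frac12$. ∎

## 5. Proof of Theorem A

Apply a rigid motion, a time shift and a parabolic dilation. We may then assume that $\Omega\subset\{0<y<\Lambda\}$, and that the space-time cylinder contains $\{z\in(-2,2)^n,\ 0<y<1\}$.

To a function $g:\Gamma\to[-1,1]$ supported in $B_0$ we associate the data $g(z)+y/\Lambda$. If $g$ is Lipschitz, and nonnegative in case (a), Lemma 3 gives a solution. It belongs to $\mathcal S(B_0)$ and has trace $g$. In case (a) it is at least $y/\Lambda>0$.

We shall construct such Lipschitz functions $g_k^\pm$, converging uniformly to one limit $g$, and a height $\delta_0>0$, such that
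$$u(0,\delta_0)-v(0,\delta_0)\ge\tfrac12\quad\text{whenever }u,v\in\mathcal S(B_0)\text{ have traces }g_k^+,\ g_k^-.\tag{9}$$
This proves the theorem. Indeed, by Lemma 3 and the Arzelà–Ascoli theorem, subsequences of the corresponding solutions converge uniformly to solutions with data $g+y/\Lambda$. By (9), the two limits differ.

### Proof of (a)

Put $L_k=2^{-k}$, $O_0=B_0$, $Z_0=\{0\}$ and $\eta_0=\frac14$.

Given $O_k,Z_k,\eta_k$, apply Proposition 10(a) with $I=[0,L_k]$ and input $(L_{k+1},0)$. We obtain a design $(E_k,G_k,P_k,r_k)$ in $O_k$ that attains $(L_k,0)$ on $Z_k$ with error $\eta_k$, at a height $\delta_k\le\eta_k$. Put $Z_{k+1}=P_k$ and $\eta_{k+1}=r_k$. Choose an open set $O_{k+1}$ with
$$P_k\subset O_{k+1}\Subset O_k\setminus E_k.$$

Extend $G_k$ to a Lipschitz function with values in $[0,L_k]$ and compact support in $O_k\setminus\overline{O_{k+1}}$. Let $\chi_k$ be a Lipschitz cutoff supported in $O_{k+1}$ and equal to $1$ on $P_k$. Define
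$$g_k^-=\sum_{j\le k}G_j,\qquad g_k^+=g_k^-+L_{k+1}\chi_k.$$
The summands have disjoint supports, and both sequences converge uniformly to $g=\sum_jG_j$.

A solution $u$ with trace $g_k^+$ is high for design $k$. If it is high for a design $j\ge1$, then $u(\cdot,\delta_j)\ge L_j-r_{j-1}$ on $P_{j-1}$, with $\delta_j\le r_{j-1}$. So it is high for design $j-1$. Descending to $j=0$ gives $u(0,\delta_0)\ge\frac34$.

In the same way, a solution $v$ with trace $g_k^-$ is low for all these designs, so $v(0,\delta_0)\le\frac14$. This is (9). ∎

### Proof of (b)

Here one design is repeated self-similarly.

Apply Lemma 4 to $\overline{B_0}\subset B_0^*$ with $a=\frac38$ and $\eta=\frac18$. This gives a height $\delta_1<1$ and a compact set $F\subset B_0^*\setminus\Sigma$. Choose a compact set $Z\subset B_0$ that contains $0$ and whose lattice translates cover $F$.

Apply Proposition 10(b) with input $(\frac1{16},-\frac1{16})$. We obtain $\delta_0\le\delta_1/2$ and a design $(E,G,P,r)$ in $B_0$ such that on $Z$,
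$$u(\cdot,\delta_0)\ge\tfrac38\ \text{ for high }u,\qquad u(\cdot,\delta_0)\le-\tfrac38\ \text{ for low }u.\tag{10}$$
Choose an open set $N$ with $P\subset N\Subset B_0\setminus E$. Extend $G$ to a Lipschitz function with $|G|\le1$ and compact support in $B_0\setminus\overline N$. Let $\chi$ be a Lipschitz cutoff supported in $N$ and equal to $1$ on $P$.

Put $\kappa=\frac14$ and
$$S(x',t)=(\ell x',\ \kappa^{q+1-p}\ell^pt).$$
If $u$ solves (1), so does $\kappa^{-1}u(Sz,\ell y)$. In the image of the tiling under $S$, call a tile *central* if its closure meets $P$. Let $\mathcal C$ consist of all tiles contained in $B^*$ for some central $B$. Write $z_B$ for the center of $B$.

For small $\ell$, these tiles lie in a fixed compact subset of $N$. By Lemma 2 we can therefore fix $\ell\le r$ with the following property: if $u\in\mathcal S(B_0)$ and $|u(\cdot,0)|\le\kappa$ on $N$, then
$$|u|\le2\kappa\quad\text{on }\overline B\times[0,\ell]\text{ for all }B\in\mathcal C.\tag{11}$$

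Define
$$g_0^\pm=G\pm\tfrac1{16}\chi,\qquad g_{k+1}^\pm(z)=G(z)+\kappa\sum_{B\in\mathcal C}g_k^\pm\big(S^{-1}(z-z_B)\big).$$
The summands have disjoint supports. So $|g_k^\pm|\le1$, and the recursion contracts the supremum norm by the factor $\kappa$. Both sequences converge to one function $g$, with
$$\|g-g_k^\pm\|_\infty\le2\kappa^k,\qquad\operatorname{Lip}(g_k^\pm)\le C^{k+1}.$$
These two bounds imply that $g$ is Hölder continuous.

We claim that every $u\in\mathcal S(B_0)$ with trace $g_k^+$ is high. This is clear for $k=0$. Assume it for $k$, and let $u$ have trace $g_{k+1}^+$. For $B\in\mathcal C$ put
$$u_B(z,y)=\kappa^{-1}u(z_B+Sz,\ell y).$$
By (11), $u_B\in\mathcal S(B_0)$, and its trace is $g_k^+$. So (10) gives $u_B(\cdot,\delta_0)\ge\frac38$ on $Z$.

If $B$ is central, this applies to all tiles in $B^*$. Then $u_B\in\mathcal S(B_0^*)$ and $u_B(\cdot,\delta_0)\ge\frac38$ on $F$. Lemma 4 gives $u_B(\cdot,\delta_1)\ge\frac14$ on $\overline{B_0}$. Hence $u(\cdot,\ell\delta_1)\ge\frac1{16}$ on $P$, and $u$ is high.

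In the same way, solutions with trace $g_k^-$ are low. Now (10) gives (9). ∎

## 6. Proof of Theorem B

(a) Let $u,v$ have the same data. If $q=1$, apply strict comparison to $u$ and $v\pm\varepsilon$.

If $p=2$, put $V(x,t)=\int_0^t(u-v)\,ds$. Then $V=0$ on $\partial_p\Omega_T$, and $\Delta V(\cdot,t)=\beta(u)-\beta(v)$ for each $t$. Suppose that $V-\varepsilon t$ has a positive maximum at $(x_0,t_0)$. Then $u-v\ge\varepsilon$ there, so $V(\cdot,t_0)$ is strictly subharmonic near its maximum point $x_0$. This is impossible. Hence $V\le0$, and by symmetry $V=0$.

(b) We use the inverse of a solution of (8). Put $\gamma=1-\mu\in(0,1)$ and
$$\phi(s)=(s_+^\gamma-c)_+^{1/\gamma},\qquad c>0.$$
Then $\phi$ is $C^1$ and convex, with $\phi'=(\phi/s)^\mu$ for $s>0$. So $H=(\phi')^{p-1}$ is continuous, nonnegative and nondecreasing. Since $\mu(p-2)=q-1$,
$$(\beta\circ\phi)'=H\beta',\qquad A(\nabla\phi(u))=H(u)A(\nabla u).$$
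Apply (2) with $k=0$ and Lipschitz approximations of $H$, and drop the nonnegative term $\zeta H'(u)|\nabla u|^p$. This shows that $\phi(u)$ is a subsolution.

At a point of $\partial_p\Omega_T$ where $u>0$, we have $\phi(u)<u\le v$. Near a point where $u\le0$, we have $\phi(u)=0\le v$. By compactness, $\phi(u(x,t))\le v(x,s)$ whenever $(x,t)$ is near $\partial_p\Omega_T$ and $|t-s|$ is small. Lemma 1 on a slightly smaller cylinder gives $\phi(u)\le v$. Let $c\to0$. ∎

## 7. Proof of Theorem C

Put $m=p-1>\frac13$.

**Lemma 11.** There is $\delta\in(0,\frac12)$ such that for all $r>1$, with $X=r-1$ and $Y=r^m-1$,
$$X+Y-m(1-\delta)XY\le2\sqrt{p(1-\delta)XY}.$$

*Proof.* The left side is negative for large $r$, uniformly in $\delta\le\frac12$. As $r\to1$, the ratio $(X+Y)/\sqrt{XY}$ tends to $p/\sqrt m$, which is less than $2\sqrt p$ because $p>4/3$. By compactness, it suffices to prove strict inequality for $\delta=0$.

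If $m\ge1$, then $mX\le Y\le mX(1+Y)$. Hence $X+Y-mXY\le pX<2\sqrt{pXY}$.

If $\frac13<m<1$, then $Y\le X\le(1+Y)^3-1$. As a function of three independent variables, $X+Y-mXY-2\sqrt{(1+m)XY}$ is convex in $X$ and strictly decreasing in $m$. At $m=\frac13$ it is negative for $X=Y$. At $m=\frac13$ and $X=(1+Y)^3-1$ it equals
$$4Y+2Y^2-\tfrac13Y^4-4Y\sqrt{1+Y+Y^2/3}\le0.\qquad∎$$

*Reduction.* By homogeneity we may replace $v$ by $\lambda v$ with $\lambda>1$, and let $\lambda\downarrow1$ at the end. Then, for $\varepsilon>0$ and $T'<T$, the set
$$Z=\{u\ge\max(v,\varepsilon),\ t\le T'\}$$
is a compact subset of $\Omega_T$.

Moreover, $v>0$ on $Z$. Indeed, by the Harnack inequality ([KK]; see [LL, §2]), if $v$ vanishes at an interior point $(x_0,t_0)$, then it vanishes for all $t\le t_0$. In that case $u$ has zero data up to time $t_0$, so it vanishes there too.

*An entropy.* With $\delta$ from Lemma 11, put
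$$F(w)=(1-w^\delta)_+^{1/\delta},\qquad\theta(u)=u\,\chi(u/\varepsilon)^N.$$
Here $N\ge\max(p,p')$ is an integer, and $\chi$ is smooth and nondecreasing, with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. For $0<w<1$ and $k=w^\delta/(1-w^\delta)$,
$$wF'=-kF,\qquad w^2F''=(1-\delta)k(1+k)F.\tag{12}$$

Let $U=u^m$, $V=v^m$, $w=V/U$ and $\mathcal E=U\theta(u)F(w)$. For $t\le T'$ the function $\mathcal E$ is supported in $Z$. Near $Z$ it is a $C^2$ function of $(U,V)$, and $\nabla U,\nabla V\in L^p$ there. Mollifying the two equations therefore gives
$$\int_\Omega\mathcal E(x,T')\,dx=-\iint_Z\mathcal D,\qquad\mathcal D=A(\nabla u)\cdot\nabla\mathcal E_U+A(\nabla v)\cdot\nabla\mathcal E_V,$$
where $\mathcal E_U=(\theta+u\theta'/m)F-\theta wF'$ and $\mathcal E_V=\theta F'$.

Put $e=\nabla u$ and $\xi=(u/v)\nabla v$. Then $A(\nabla v)=wA(\xi)$ and $u\nabla w=mw(\xi-e)$. Hence
$$\mathcal D=\Big(\theta+\frac{u\theta'}m\Big)'F\,|e|^p+\theta'\,wF'\,\mathcal P+m\frac\theta u\,w^2F''\,\mathcal Q,$$
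where
$$\mathcal P=A(e)\cdot(\xi-e)+e\cdot(A(\xi)-A(e)),\qquad\mathcal Q=(A(\xi)-A(e))\cdot(\xi-e)\ge0.$$

*The region $u\ge2\varepsilon$.* Here $\theta=u$, and we claim that $\mathcal D\ge0$. This is clear if $e=0$ or $w\ge1$. Otherwise normalize $|e|=1$, put $r=|\xi|$, and let $X=r-1$, $Y=r^m-1$. Then $\mathcal P\le X+Y$ and $\mathcal Q\ge XY\geq0$. By (12),
$$\mathcal D/F\ge p'-k\,[X+Y-m(1-\delta)XY]+m(1-\delta)k^2XY.$$
For $r\le1$ the bracket is nonpositive. For $r>1$ the quadratic in $k$ is nonnegative by Lemma 11, since $mp'=p$.

*The region $\varepsilon<u<2\varepsilon$.* Here $|(\theta+u\theta'/m)'|\le C$ and $0\le\theta'\le C\chi^{N-1}$, with $C$ independent of $\varepsilon$. We also have $w|F'|\le1$, $w^2F''\ge\frac12w|F'|$ and $\mathcal Q\ge c|\xi|^p-C|e|^p$. Thus
$$\mathcal D\ge-C|e|^p+w|F'|\Big[c\chi^N|\xi|^p-C\chi^{N-1}\big(|e|^{p-1}|\xi|+|e||\xi|^{p-1}\big)\Big]\ge-C|e|^p,$$
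by Young's inequality and the choice of $N$.

Combining the two regions,
$$\int_\Omega\mathcal E(x,T')\,dx\le C\iint_{\{\varepsilon<u<2\varepsilon\}}|\nabla u|^p.$$
The right side tends to $0$ with $\varepsilon$, because $u$ has finite energy. Hence $u^pF(w)=0$ at time $T'$ wherever $u>0$. This means $u\le v$. ∎
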